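# Damped waves and eigenfunctions on quarter-pinched manifolds of any dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a generic strictly quarter-pinched metric of negative curvature on a closed manifold of any dimension, we prove that every nonzero damping gives exponential energy decay, that every semiclassical measure has full support, and that the Schrödinger equation is observable from every open set. For every such metric, generic or not, decay and observability hold whenever the uncontrolled set contains no horocycle. No pressure or entropy condition is needed.

## 1. Introduction

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $d=n+1\ge2$, with geodesic flow $\varphi_t$. For $0\le a\in C^\infty(M)$, consider the damped wave equation and its energy:
$$(\partial_t^2-\Delta+2a\partial_t)v=0,\qquad \mathcal E(t)=\tfrac12\int_M|\nabla v|^2+|\partial_tv|^2 .$$
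For a function $a\ge0$ on $M$ or on $S^*M$, the undamped set is
$$K(a)=\{\rho\in S^*M:\ a(\varphi_t\rho)=0\ \text{for all }t\in\mathbb R\}.$$
In negative curvature one expects that waves cannot concentrate on $K(a)$ unless $a\equiv0$.

### Previous results

* **Thin sets.** Rivière [Ri2] proved non-concentration of eigenmodes near hyperbolic sets of negative pressure. The appendix with Nonnenmacher gives an eigenvalue-free strip of inverse logarithmic width. Schenck [Sc] and Nonnenmacher [No1] obtained spectral gaps under pressure conditions. The entropy bounds of [An, AN] exclude concentration of eigenfunctions on thin sets.
* **Surfaces.** Using the fractal uncertainty principle of Bourgain–Dyatlov [BD], Dyatlov–Jin [DJ] and Jin [Ji] removed all thinness conditions on hyperbolic surfaces. Dyatlov–Jin–Nonnenmacher [DJN] did so on all Anosov surfaces.
* **Locally symmetric spaces.** Athreya–Dyatlov–Miller [ADM] treated complex hyperbolic manifolds, and Kim–Miller [KM] treated real hyperbolic manifolds using Cohen's uncertainty principle [Co]. In both cases the support of a semiclassical measure contains the cosphere bundle of a compact totally geodesic submanifold of dimension at least two.

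To my knowledge, no result for arbitrary open sets was known in dimension $d\ge3$ for a negatively curved metric that is not locally symmetric. See the recent survey [No2].

### New results

Let $\mathcal G$ be the space of smooth metrics on $M$ with sectional curvature in $(-4,-1)$, with the $C^\infty$ topology.

**Theorem A.** *For every $g$ in a dense $G_\delta$ subset of $\mathcal G$, the following hold.*

1. *For every $0\le a\in C^\infty(M)$ with $a\not\equiv0$ and every $s>0$, there are $C,\gamma>0$ such that*
$$\mathcal E(t)\le Ce^{-\gamma t}\|(v,\partial_tv)|_{t=0}\|^2_{H^{1+s}\times H^s},\qquad t\geq 0. \tag{1.1}$$
2. *Every semiclassical measure has support $S^*M$. For every nonempty open $\mathcal O\subset M$, all Laplace eigenfunctions satisfy $\|u\|_{L^2(\mathcal O)}\ge c_{\mathcal O}\|u\|_{L^2(M)}$, with $c_{\mathcal O}>0$.*
3. *For every such $\mathcal O$ and every $t_0>0$, there is $C$ with $\|u\|^2\le C\int_0^{t_0}\|e^{it\Delta}u\|^2_{L^2(\mathcal O)}dt$ for all $u\in L^2(M)$.*

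The analytic part of the proof does not use genericity. It uses only the following hypothesis.

**(R)** *The curvature lies in $[-b^2,-1]$, and the weak stable and unstable bundles are $C^{1+\alpha}$ for some $\alpha\in(0,1)$.*

This holds when $b<2$ [HP, Ha], and for any $b$ when $d=2$ [HK]. Under (R), each strong stable or unstable leaf has a canonical affine structure (§2). We call a complete straight line in such a leaf a **horocycle**. On surfaces and in constant curvature this is the usual notion.

**Theorem B.** *Assume (R).*

1. *Let $0\le a\in C^\infty(M)$, and suppose $K(a)$ contains no horocycle. For every $\varepsilon\in(0,1)$ there is $\gamma>0$ such that*
$$\|(-\Delta-2i\tau a-\tau^2)^{-1}\|_{L^2\to L^2}\le|\operatorname{Re}\tau|^{\varepsilon-1}\quad\text{for }|\operatorname{Im}\tau|\le\gamma,\ |\operatorname{Re}\tau|\ge1/\gamma. \tag{1.2}$$
*Moreover, (1.1) holds.*
2. *Let $p\in S^0(T^*M)$, and suppose $K(|p|^2)$ contains no horocycle. Then, for small $h$ and all $u\in H^2(M)$,*
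$$\|u\|\le C\|\operatorname{Op}_h(p)u\|+C\frac{\log(1/h)}h\|(-h^2\Delta-1)u\|. \tag{1.3}$$

**Theorem C.** *For every $g$ in a dense $G_\delta$ subset of $\mathcal G$, the orbit of every horocycle under the geodesic flow is dense in $S^*M$.*

Theorems B and C imply Theorem A. For $g$ as in Theorem C, no proper closed invariant set contains a horocycle. This gives A(1) and A(2), the finitely many low eigenspaces being handled by unique continuation. By (1.3) and unique continuation we also have
$$\|u\|\le C\|u\|_{L^2(\mathcal O)}+m(\lambda)\|(\Delta+\lambda)u\|\qquad(\lambda\in\mathbb R),$$
with $m$ bounded and tending to $0$ at infinity. Such an estimate implies observability in any time [BZ, Mi], which is A(3).

Theorem B also has consequences for individual metrics satisfying (R):

* The support of every semiclassical measure contains a horocycle.
* There is a spectral gap whenever $K(a)$ has topological dimension at most one, however large its entropy.
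* On a real hyperbolic manifold, (1.1) holds if $\{a>0\}$ meets every compact immersed totally geodesic submanifold of dimension at least two. Indeed, the orbit closure of a horocycle is the cosphere bundle of such a submanifold [KM].

We do not prove the conclusions of Theorem A for every negatively curved metric. Both (R) and the absence of horocycles are used essentially.

### Method

We show that a slowly damped mode lives on trajectories that are undamped both in the near future and about one local Ehrenfest time in the past. On a horosphere, the first condition restricts position and the second restricts frequency. In §3 we prove an uncertainty principle showing that the two are incompatible.

This strategy comes from [BD, DJ], and local Ehrenfest times from [Ri1, DJN]. However, the flow is not conformal on its leaves, so our sets need not be porous on lines, and [Co] does not apply. We use instead a compactness argument and a uniqueness lemma modelled on Sjöstrand's proof of Kashiwara's "watermelon" theorem [Sj].

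To reach the distant past we use an escape function, quantized by a horospherical wave-packet transform (§§4–5). Waves are only ever propagated for time one. Theorem C is proved in §7 by random conformal perturbation.

Standard semiclassical facts are used as in [Zw].

## 2. Affine coordinates on horospheres

Assume (R) until §7. We identify vectors with covectors and write $\pi$ for the projection to the base. The flow is extended homogeneously to $T^*M\setminus0$, and objects attached to points of $S^*M$ are extended with degree zero. In this section we work equivariantly on the universal cover $\widetilde M$.

For $\rho=(x,\eta)$, put
$$\beta_\rho(z)=|\eta|\lim_{t\to\infty}\big(\operatorname{dist}(z,\pi\varphi_{-t}\rho)-t\big),\qquad H_{x,z}\eta=d\beta_\rho(z).$$
The graph of $d\beta_\rho$ is the weak unstable leaf of $\rho$. By the stable manifold theorem, $\beta_\rho$ depends continuously on $\rho$ in $C^\infty_{\rm loc}$.

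**Lemma 2.1.** *After decreasing $\alpha$, the map $\eta\mapsto\beta_{(x,\eta)}$ is $C^{1+\alpha}$ from $\{\frac14\le|\eta|\le4\}$ into $C^k(B(x,R))$, uniformly in $x$, for all $k$ and $R$. The maps $H_{x,z}$, $z\in B(x,R)$, are uniformly bi-Lipschitz.*

*Proof.* The weak unstable distribution is $C^{1+\alpha}$ and transverse to the fibres. So $H_{x,z}$ is obtained by solving an ODE with $C^{1+\alpha}$ coefficients along $[x,z]$. It is therefore $C^{1+\alpha}$, with inverse $H_{z,x}$.

Integrating $d\beta_\rho$, we see that $\beta_{(x,\eta+\xi)}+\beta_{(x,\eta-\xi)}-2\beta_{(x,\eta)}$ is $O(|\xi|^{1+\alpha})$ in $C^0$. It is bounded in every $C^j$, so by interpolation it is $O(|\xi|^{1+\alpha/2})$ in every $C^k$. The characterization of Hölder classes by second differences finishes the proof. ∎

Set $\Psi_\rho=\partial_\eta\beta_\rho:\widetilde M\to T_x\widetilde M$ and $E_\rho=\eta^\perp\subset T_x\widetilde M$. Then $\Psi_\rho(x)=0$, $d\Psi_\rho(x)=I$, and $d\Psi_\rho(z)=(\partial_\eta H_{x,z})^T$.

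**Lemma 2.2.** *For $|\eta|=1$ there is a diffeomorphism $U^+_\rho$ from $E_\rho$ onto the strong unstable leaf $W^u(\rho)$, continuous in $\rho$ in $C^\infty_{\rm loc}$. There are linear isomorphisms $D_t^+(\rho)$ and $L_\rho(y)$ such that*
$$\Psi_\rho(\pi\varphi_tU_\rho^+y)=y+t\eta, \tag{2.1}$$
$$\varphi_tU^+_\rho y=U^+_{\varphi_t\rho}(D_t^+y),\qquad e^t|y|\le|D_t^+y|\le e^{bt}|y|\quad(t\ge0), \tag{2.2}$$
$$U^+_\rho(y+L_\rho(y)w)=U^+_{\rho'}w,\qquad\rho'=U_\rho^+y, \tag{2.3}$$
$$\|L_\rho(y)^{\pm1}\|\le C\langle y\rangle^b,\qquad\|L_\rho(y)^{\pm1}\|\le1+C_R|y|\quad(|y|\le R). \tag{2.4}$$

*Proof.* Euler's identity gives $\eta\cdot\Psi_\rho=\beta_\rho$. Differentiating $|d\beta_\rho|^2=|\eta|^2$ in $\eta$ gives $d\Psi_\rho(\nabla\beta_\rho)=\eta$. Thus $\Psi_\rho\circ\pi$ maps $W^u(\rho)$ into $E_\rho$ and turns the flow on the weak leaf into translation.

For $\rho'=(x',H_{x,x'}\eta)$, differentiating $\beta_\rho=\beta_\rho(x')+\beta_{\rho'}$ in $\eta$ gives
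$$\Psi_\rho=\Psi_\rho(x')+d\Psi_\rho(x')\,\Psi_{\rho'}.$$
Take $\rho'=\varphi_t\rho$. Then the maps $\Psi\circ\pi$ intertwine $\varphi_t$ with a linear map $D_t^+$. Differentiating at $\rho$ identifies $D_t^+$ with the unstable Jacobi tensor, so Rauch comparison gives the bounds in (2.2).

The map $\Psi_\rho\circ\pi$ is a diffeomorphism between uniform neighbourhoods of $\rho\in W^u(\rho)$ and $0\in E_\rho$. The backward flow contracts every compact set into these neighbourhoods, so the map is a global diffeomorphism. Let $U_\rho^+$ be its inverse.

Taking $\rho'=U_\rho^+y$ gives (2.3), with $L_\rho(y)=d\Psi_\rho(x')|_{E_{\rho'}}$. From (2.2) and (2.3),
$$L_{\varphi_t\rho}(D_t^+y)\,D_t^+(\rho')=D_t^+(\rho)\,L_\rho(y). \tag{2.5}$$
For small $y$, (2.4) follows from smoothness. For general $y$, flow backward for time $\log\langle y\rangle+C$ and use (2.5). ∎

Time reversal gives parametrizations $U_\rho^-$ of the strong stable leaves. They have the same properties, with $\varphi_{-t}U^-_\rho y=U^-_{\varphi_{-t}\rho}(D_t^-y)$. A horocycle is the image of an affine line under some $U_\rho^\pm$.

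**Standing assumption for §§3–6.** We fix $0\le a\in C^\infty(S^*M)$ such that $K=K(a)$ contains no horocycle. By compactness there are $R_0\ge1$ and $\varepsilon_0\in(0,1)$ such that $A=\int_{-R_0}^{R_0}a\circ\varphi_t\,dt$ has the following property.

**(H)** *For every $\rho$, every unit vector $e\in E_\rho$ and each sign, there is $|\tau|\le R_0$ such that $A(U^\pm_\rho y)\ge2\varepsilon_0$ whenever $|y-\tau e|\le2\varepsilon_0$.*

## 3. An uncertainty principle on horospheres

Call a unit vector $\omega$ a *normal* of a closed set $X\subset\mathbb R^n$ if $\operatorname{dist}(x_0+s_0\omega,X)=s_0$ for some $x_0\in X$ and $s_0>0$.

**Lemma 3.1.** *Let $f\in\mathcal S'(\mathbb R^n)$, $X=\operatorname{supp}f$ and $Y=\operatorname{supp}\hat f$. If $\omega$ is a normal of $X$, then $\operatorname{dist}(\lambda\omega,Y)=o(|\lambda|)$ as $\lambda\to\pm\infty$.*

*Proof.* We may take $x_0=0$. Suppose that $\operatorname{dist}(\pm\lambda_j\omega,Y)\ge c\lambda_j$ for a fixed sign and a sequence $\lambda_j\to\infty$. For $z=x+iy\in\mathbb C^n$, let
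$$F_j(z)=\Big(\frac{\lambda_j}{2\pi}\Big)^{n/2}\big\langle f,e^{-\lambda_j(z-\cdot)^2/2}\big\rangle=(2\pi)^{-n}\big\langle\hat f(\xi),e^{iz\cdot\xi-|\xi|^2/2\lambda_j}\big\rangle .$$
The functions $u_j=2\lambda_j^{-1}\log|F_j|$ are plurisubharmonic. Since $f$ and $\hat f$ are tempered, the two formulas give, locally uniformly,
$$u_j(z)\le|y|^2-\max\{\operatorname{dist}(x,X),\operatorname{dist}(-y,Y/\lambda_j)\}^2+o(1).$$

Let $u$ be the upper semicontinuous regularization of $\limsup u_j$. The function
$$k(\zeta)=u(\zeta\omega)+\operatorname{Re}\zeta^2,\qquad\zeta=s+it\in\mathbb C,$$
is subharmonic or identically $-\infty$. It satisfies $k\le s^2$ everywhere, $k\le0$ for $0\le s\le s_0$, and $k(\mp i)\le-c^2$.

By upper semicontinuity and the strong maximum principle, $k<0$ throughout the strip $0<s<s_0$. Comparison on the rectangle $[0,s_0/2]\times[-\frac\pi2,\frac\pi2]$ then gives $k\le-c'\sinh s\cos t$ there, with $c'>0$. The mean value inequality on a small circle $|\zeta|=\varepsilon$ yields
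$$u(0)=k(0)\le\varepsilon^2-c''\varepsilon<0 .$$
By upper semicontinuity and Hartogs' lemma, $F_j\to0$ uniformly near $0$. But $F_j|_{\mathbb R^n}\to f$ in $\mathcal S'$. This contradicts $0\in X$. ∎

Let $Y$ be a subset of a Euclidean $n$-space, let $\xi\in Y$, and let $B$ be a linear map into another Euclidean $n$-space. We say $Y$ is *porous at $(\xi,B)$* if, for every $\omega$ with $B\omega\ne0$, there is $\tau\in\mathbb R$ such that
$$|\tau B\omega|\le R_0\qquad\text{and}\qquad|B(\xi'-\xi-\tau\omega)|\ge\varepsilon_0\quad\text{for all }\xi'\in Y. \tag{3.1}$$
We say $Y$ is *$r$-porous* if, for each $\xi\in Y$, this holds along a continuous path of maps $B$ that starts with $\|B\|\le e^{-(3b+1)r}$ and ends with $\|B\|\ge e^{-2r}$. No bound on $B^{-1}$ is assumed.

Define
$$X_\rho=\{y\in E_\rho:\ |y|\le1,\ A(\varphi_{3r}U_\rho^+y)\le\varepsilon_0\},$$
and write $1_Y(D)$ for the Fourier multiplier with symbol $1_Y$.

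**Proposition 3.2.** *There are $c_1,r_0>0$ such that $\|1_{X_\rho}1_Y(D)\|^2_{L^2\to L^2}\le1-c_1$ for all $r\ge r_0$, all $\rho$, and all measurable $r$-porous sets $Y\subset E_\rho$.*

*Proof.* Suppose not. Then there is a sequence of data $r\to\infty$, $\rho$, $Y$, $f$ with
$$f=1_Y(D)f,\qquad\|f\|=1,\qquad\|f^c\|\le\epsilon\to0,$$
where $f^c=(1-1_{X_\rho})f$ and $\epsilon>0$. We identify all the spaces $E_\rho$ isometrically with $\mathbb R^n$.

*Step 1: rescaling.* Put $\rho_y=\varphi_{3r}U_\rho^+y$ and $M_y=L_\rho(y)D_{3r}^+(U^+_\rho y)^{-1}$. Then
$$\varphi_{3r}U^+_\rho(y+M_yw)=U^+_{\rho_y}w. \tag{3.2}$$
For $|y|\le2$ we have $\|M_y\|\le Ce^{-3r}$ and $\|M_y^{-1}\|\le Ce^{3br}$.

Given $y,y'$, define $w,w'$ by $y'=y+M_yw$ and $y=y'+M_{y'}w'$. By (2.3) and (3.2), $M_{y'}=M_yL_{\rho_y}(w)$. Hence (2.4) gives
$$\langle w'\rangle\le C\langle w\rangle^{b+1},\qquad|\det M_{y'}/\det M_y|^{\pm1}\le C\langle w\rangle^{nb},$$
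and the same holds with $w$ and $w'$ exchanged.

For fixed $y'$ and a large fixed $N$, consider $\int_{|y|\le2}\langle w\rangle^{-2N}|\det M_y|^{-1}dy$. Changing variables from $y$ to $w'$ shows that this integral is at most $C_N$ for all $y'$, and at least $c_N>0$ for $|y'|\le1$.

For $\phi\in L^2$, put $\phi_{y,\xi}(w)=e^{-i\xi\cdot w}\phi(y+M_yw)$. Introduce the norms
$$\|\phi\|_{(j)}=\|\langle w\rangle^{-N-j}\phi\|_{H^{-n-j}},\qquad j=0,1.$$
By Plancherel's theorem, $\int\|e^{-i\xi\cdot w}\phi\|^2_{H^{-k}}d\xi$ is a constant multiple of $\|\phi\|^2$ when $k>n/2$. Therefore, for $j=0,1$,
$$c\|\phi\|^2_{L^2(|y|\le1)}\le\int_{|y|\le2}\int\|\phi_{y,\xi}\|_{(j)}^2\,d\xi\,dy\le C\|\phi\|^2 .$$
Applying this to $f$ and $f^c$, we find $|y|\le2$ and $\xi$ such that
$$\|f_{y,\xi}\|_{(0)}^2+\epsilon^{-2}\|f^c_{y,\xi}\|_{(0)}^2\le C\|f_{y,\xi}\|^2_{(1)} .$$

*Step 2: the limit.* Bounded sets for $\|\cdot\|_{(0)}$ are precompact for $\|\cdot\|_{(1)}$. Along a subsequence, $f_{y,\xi}/\|f_{y,\xi}\|_{(1)}$ therefore converges to a nonzero $f_\infty\in\mathcal S'$. We may also assume that $\rho_y\to\rho_\infty$ in $S^*M$, together with the chosen frames.

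By (3.2), $f_{y,\xi}=f^c_{y,\xi}$ wherever $A(U^+_{\rho_y}w)>\varepsilon_0$. So $f_\infty$ vanishes on $\{A\circ U^+_{\rho_\infty}>\varepsilon_0\}$. By (H) and (2.3), the set $X_\infty=\operatorname{supp}f_\infty$ contains no affine line.

Each point of $Y_\infty=\operatorname{supp}\hat f_\infty$ is a limit of points of the sets $M_y^TY-\xi$. At each of their points, these sets are porous along a path of maps $BM_y^{-T}$ whose norm goes from at most $Ce^{-r}$ to at least $ce^r$.

Fix $\xi_\infty\in Y_\infty$ and $\lambda>0$. At points converging to $\xi_\infty$, choose maps of norm $1/\lambda$ on these paths, and pass to the limit in (3.1). We obtain $B_\lambda$, with $\|B_\lambda\|=1/\lambda$, such that $Y_\infty$ is porous at $(\xi_\infty,B_\lambda)$.

*Step 3: the contradiction.* Let $\lambda\to\infty$ along a sequence for which $\lambda B_\lambda\to B_\infty$. Then $\|B_\infty\|=1$. If $\omega$ is a unit vector with $B_\infty\omega\neq0$, then (3.1) gives numbers $\tau_\lambda$ with
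$$\varepsilon_0\lambda\le|\tau_\lambda|\le C_\omega\lambda,\qquad\operatorname{dist}(\xi_\infty+\tau_\lambda\omega,Y_\infty)\ge\varepsilon_0\lambda .$$
By Lemma 3.1, $\omega$ is not a normal of $X_\infty$. So all normals lie in the proper subspace $\ker B_\infty$.

Take $e\ne0$ orthogonal to $\ker B_\infty$. Almost everywhere, the gradient of the Lipschitz function $\operatorname{dist}(\cdot,X_\infty)$ is zero or a normal. This function is therefore constant in the direction $e$. Thus $X_\infty$ contains a line, a contradiction. ∎

## 4. A horospherical wave-packet transform

From now on $r$ is large and fixed, and
$$\delta=e^{-r/2}.$$
We let $h\to0$. The constants $C,c$ are independent of $r$ and $h$. The terms $O_r(\cdot)$ and $o(\cdot)$, and the required smallness of $h$, may depend on $r$. Put $P=h\sqrt{-\Delta}$, and give $\Omega=\{\frac12<|\eta|<2\}\subset T^*M$ the measure $dx\,d\eta$.

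An *amplitude* is a measurable family $c_\rho\in C_c^\infty(B(x,C\delta))$, indexed by $\rho=(x,\eta)\in\Omega$, with $|\nabla^kc_\rho|\le C_k\delta^{-d/2-k}$. Define
$$T_cu(\rho)=(2\pi h)^{-d/2}\int e^{-i\beta_\rho(z)/h}c_\rho(z)u(z)\,dz .$$
For $\rho,\rho'$ with $\operatorname{dist}(x,x')\le C\delta$, set
$$\mathsf d(\rho,\rho')=1+\delta|H_{x,x'}\eta-\eta'|/h.$$

**Lemma 4.1.** *The kernel of $T_cT_{c'}^*$ is supported in $\operatorname{dist}(x,x')\le C\delta$ and is bounded by $C_Nh^{-d}\mathsf d^{-N}$ for every $N$. Hence $T_c:L^2(M)\to L^2(\Omega)$ has norm at most a constant times the sum of finitely many of the $C_k$.*

*Proof.* Let $\mu=|H_{x,x'}\eta-\eta'|$. By Lemma 2.1, the gradient of $\beta_\rho-\beta_{\rho'}$ has size comparable to $\mu$ on the supports, and its higher derivatives are $O(\mu)$. Rescale $z$ by $\delta$ and integrate by parts to get the kernel bound. The norm bound follows from Schur's test, since $h^{-d}\delta^d(h/\delta)^d=1$. ∎

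Choose real functions $\chi_x$, supported in $B(x,\delta)$ and obeying the amplitude bounds, with $\int\chi_x(z)^2dx=1$ for all $z$. Choose $\psi\in C_c^\infty((\frac12,2);[0,1])$ equal to $1$ near $1$. Let $T=T_c$, where from now on
$$c_\rho=\chi_xJ_\rho,\qquad J_\rho(z)=\psi(|\eta|)\,|\det d\Psi_\rho(z)|^{1/2}.$$

**Lemma 4.2.** *There is $\nu>0$ such that $T^*T=\psi(P)^2+O_r(h^\nu)$ on $L^2(M)$.*

*Proof.* We have $T^*T=\int\chi_x\mathcal I_x\chi_x\,dx$, where $\mathcal I_x$ has kernel
$$(2\pi h)^{-d}\int e^{i(\beta_\rho(z)-\beta_\rho(z'))/h}J_\rho(z)J_\rho(z')\,d\eta .$$
Work in a small coordinate cube around $x$, and let $\mu=1/(2d+4)$. A Whitney decomposition splits the pairs $(z,z')$ into two parts:

* products $Q\times Q'$ of dyadic cubes of side $\sigma\gtrsim h^{1-\mu}$, at distance comparable to $\sigma$;
* a neighbourhood of the diagonal of width comparable to $h^{1-\mu}$.

Consider a product $Q\times Q'$. Pick $z_0\in Q$, write $z=z_0+\sigma Z$, and put
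$$\tilde h=h/\sigma,\qquad \tilde\beta_\eta(Z)=\big(\beta_\rho(z)-\beta_\rho(z_0)\big)/\sigma .$$
These phases satisfy the bounds of Lemma 2.1 uniformly. The proof of Lemma 4.1, with $x$ fixed, shows that an operator with kernel $\tilde h^{-d/2}e^{i\tilde\beta_\eta(Z)/\tilde h}J(\eta,Z)$ is bounded from $L^2_\eta$ to $L^2_{Z,\rm loc}$. Its norm is controlled by finitely many $Z$-derivatives of $J$.

Mollify the phase and the amplitude in $\eta$, with an even mollifier, at scale $\tilde h^{1-\alpha/4}$. In every $C^k_Z$ norm, the phase changes by $O(\tilde h^{1+\alpha/2})$ and the amplitude by $O(\tilde h^{\alpha/2})$. Both changes can be absorbed into the amplitude, so $1_Q\mathcal I_x1_{Q'}$ changes by $O(\tilde h^{\alpha/2})$ in norm.

Since $\Psi_\rho$ is locally bi-Lipschitz, the $\eta$-gradient of the mollified phase difference is bounded below on $Q\times Q'$. Each integration by parts in $\eta$ gains $\tilde h^{\alpha/4}$, so the mollified kernel is $O(\tilde h^\infty)$. Thus
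$$\|1_Q\mathcal I_x1_{Q'}\|\le C(h/\sigma)^{\alpha/2}.$$
At each scale, a cube occurs in boundedly many products. The first part therefore has total norm $O(h^{\mu\alpha/2})$.

Near the diagonal, expand in $z'-z$ and substitute $\zeta=H_{x,z}\eta$. The kernel becomes
$$(2\pi h)^{-d}\int_{T_z^*M}e^{i\zeta\cdot(z-z')/h}\psi(|\zeta|)^2d\zeta+O(h^{-d+1-2\mu}).$$
By Schur's test the error has norm $O(h^{1-(d+2)\mu})=O(h^{1/2})$. The main term is $O(h^\infty)$ outside our neighbourhood of the diagonal, and it defines a pseudodifferential operator with principal symbol $\psi^2$. Integrating in $x$ finishes the proof. ∎

Let $V$ be $e^{-i\sqrt{-\Delta}}$ or, when $a$ is a function on $M$, $e^{-i\sqrt{-\Delta}-a}$. In both cases $\|V\|\le1$.

**Lemma 4.3.** *There is an amplitude $c'$, with constants independent of $r$, such that $(TVu)\circ\varphi_1=T_{c'}u+O_r(h)\|u\|$. For $p\in C_c^\infty(T^*M)$,*
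$$T\operatorname{Op}_h(p)=T_{c^p}+O_r(h),\qquad c^p_\rho(z)=c_\rho(z)\,p(z,d\beta_\rho(z)). \tag{4.1}$$
*In particular, $\|T\operatorname{Op}_h(p)-pT\|\le C_p\delta+O_r(h)$.*

*Proof.* Apply the WKB expansion to $V^*(c_{\varphi_1\rho}e^{i\beta_{\varphi_1\rho}/h})$. The weak unstable leaf is an invariant graph, so there are no caustics, and the resulting phase is $\beta_{\varphi_1\rho}+|\eta|=\beta_\rho$. The leading coefficient is $c_{\varphi_1\rho}$ composed with the time-one map of the leaf, multiplied by a function with uniformly bounded derivatives. This gives $c'$.

The later terms contribute $O_r(h)$ by Lemma 4.1. After sufficiently many terms, the remainder is $O_r(h)$ in Hilbert–Schmidt norm. The same argument, using stationary phase, gives (4.1). Finally, $(c^p_\rho-p(\rho)c_\rho)/\delta$ is an amplitude. ∎

## 5. An escape function

Put $\ell(\rho,t)=-\log\big(h\|D_t^-(\rho)\|\big)$ for $t\ge0$. It vanishes at the local Ehrenfest time, and it has three properties.

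* **(L1)** As a function of $t$, its slope lies in $[-b,-1]$. Also $\ell(\varphi_{-s}\rho,t-s)-\ell(\rho,t)\in[s,bs]$ for $0\le s\le t$.
* **(L2)** If $\rho'=U_\rho^-w$ and $|D_t^-w|\le R$, then $|\ell(\rho',t)-\ell(\rho,t)|\le C_R|D_t^-w|$.
* **(L3)** If $\rho'$ is at distance $\epsilon\le1$ from $\rho$ along its weak unstable leaf, then $|\ell(\rho',t)-\ell(\rho,t)|\le C\epsilon$.

Property (L1) follows from (2.2), and (L2) from (2.4) and (2.5). For (L3), note that weak unstable holonomy between strong stable leaves commutes with the flow. By (R), its derivative over a distance $O(\epsilon)$ changes lengths by a factor $1+O(\epsilon)$. Apply this at times $0$ and $-t$.

Let $\Lambda=3b+3$. Let $\theta$ be the continuous function equal to $0$ on $(-\infty,r]$, equal to $1$ on $[\Lambda r,\infty)$, and affine in between. Define
$$G(\rho)=\int_0^\infty a(\varphi_{-t}\rho)\,\theta(\ell(\rho,t))\,dt,\qquad a_1=\int_0^1a\circ\varphi_{-t}\,dt .$$
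Then $0\le G\le C\log(1/h)$. For small $h$,
$$G\circ\varphi_{-1}-G=q-a_1, \tag{5.1}$$
where
$$q(\rho)=\int_1^\infty a(\varphi_{-t}\rho)\big[\theta(\ell(\varphi_{-1}\rho,t-1))-\theta(\ell(\rho,t))\big]dt .$$
By (L1),
$$\frac1{\Lambda r}\int_{\{r\le\ell(\rho,t)\le\Lambda r-1\}}a(\varphi_{-t}\rho)\,dt\le q(\rho)\le C. \tag{5.2}$$
So $q$ detects damping about one Ehrenfest time in the past.

**Lemma 5.1.** *If $\rho,\rho'\in\Omega$ and $\operatorname{dist}(x,x')\le C\delta$, then $|G(\rho)-G(\rho')|\le C\log(1+\delta\,\mathsf d(\rho,\rho'))$. Consequently, for $W=e^{\kappa G}$ with $0<\kappa\le c$, and any two amplitudes $c',c''$,*
$$\|WT_{c'}T_{c''}^*W^{-1}-T_{c'}T_{c''}^*\|\le C\kappa\delta. \tag{5.3}$$

*Proof.* First, a displacement of size $\epsilon\le1$ along a weak unstable leaf changes $G$ by $O(\epsilon)$. In the flow direction this is the computation behind (5.1). In a strong unstable direction, the factor $a$ changes by $O(\epsilon e^{-t})$. By (L3), the factor $\theta$ changes by $O(\epsilon/r)$, on a time interval of length $O(r)$.

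At a cost $O(\delta)$ we may therefore replace $\rho$ by $(x',H_{x,x'}\eta)$. Put $\mu=\delta\mathsf d\ge\delta$. If $\mu\ge h^{-1/2}$, the bound $G\le C\log(1/h)$ suffices.

Otherwise, the two points are at distance at most $he^r\mu$, which is small. Normalize them to unit length. By local product structure, a further weak unstable displacement of size $O(he^r\mu)$ reduces us to $\rho'=U_\rho^-w$ with $|w|\le Che^r\mu$.

Choose $t_0$ with $\ell(\rho,t_0)=r+\log(1+\mu)$. For $0\le t\le t_0$,
$$|D_t^-w|\le C\mu e^{r-\ell(\rho,t)}\le C\frac\mu{1+\mu}e^{t-t_0}.$$
By (L2), the integrals over $[0,t_0]$ defining $G(\rho)$ and $G(\rho')$ differ by at most $C\mu/(1+\mu)\le C\log(1+\mu)$. By (L1) and (L2), both integrands vanish for $t\ge t_0+C\log(1+\mu)$. This proves the first assertion.

It follows that $|W(\rho)/W(\rho')-1|\le(1+\delta\mathsf d)^{C\kappa}-1\le C\kappa\delta\mathsf d$. Lemma 4.1 and Schur's test give (5.3). ∎

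We now transfer the uncertainty principle to the manifold.

**Proposition 5.2.** *There is $c_2>0$ such that the following holds for every large $r$. Let $h\to0$, $\|v\|\to1$ and $\|Tv\|\to1$. Suppose the sequence $v$ has a semiclassical measure of mass one, supported in a compact subset of the cone over $K$ in $T^*M\setminus0$. Then*
$$\liminf\int_\Omega q\,|Tv|^2\ge c_2/r .$$

*Proof.* Let $F=Tv$ and $\mathcal Z=\{q\le\varepsilon_0/(\Lambda r)\}$. It suffices to prove that $\liminf\|F\|^2_{L^2(\Omega\setminus\mathcal Z)}\ge c_1/2$.

*Step 1: position.* Choose $p\in C_c^\infty(T^*M\setminus0)$ equal to $1$ near the support of the measure, such that $A\circ\varphi_t\le\varepsilon_0/2$ on $\operatorname{supp}p$ for $|t|\le3r+1$. By (4.1), $F=T_{c^p}v+o(1)$.

Define $f_\rho\in L^2(T_xM)$ by
$$\hat f_\rho(\xi)=(2\pi h)^{-d/2}\int e^{-i\xi\cdot\Psi_\rho(z)}e^{-i\beta_\rho(z)/h}c^p_\rho(z)v(z)\,dz .$$
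It is supported in $\Psi_\rho(\operatorname{supp}c_\rho^p)$. By (2.1) and the choice of $p$, the $\epsilon_1$-neighbourhood of this set lies in $X_\rho+\mathbb R\eta$, for some $\epsilon_1=\epsilon_1(r)>0$. Choose a radial Schwartz function $\zeta$ with $\|\zeta\|_{L^2}=1$ whose inverse Fourier transform is supported in $B(0,\epsilon_1)$. Then $\zeta(D)f_\rho$ is supported in $X_\rho+\mathbb R\eta$.

Fix a measurable orthonormal trivialization of $TM$. For each fixed $\xi$,
$$\|\hat f_\rho(\xi)\|_{L^2(d\rho)}\le C_r\langle\xi\rangle^C,\qquad\|\hat f_\rho(\xi)-F(x,\eta+h\xi)\|_{L^2(d\rho)}\to0. \tag{5.4}$$
Both follow from Lemma 4.1. For the second, Lemma 2.1 shows that $\hat f_\rho(\xi)-T_{c^p}v(x,\eta+h\xi)$ is a transform of $v$ whose amplitude is $O_{r,\xi}(h^\alpha)$ in every $C^k$.

*Step 2: frequency.* Choose $R=R(r)$ with $\int_{|\xi|>R}|\zeta|^2\le c_1/2$. Let $Y_\rho$ be the orthogonal projection to $E_\rho$ of the compact set
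$$\{\xi:\ |\xi|\le R,\ (x,\eta+h\xi)\in\mathcal Z\}.$$
We claim that $Y_\rho$ is $r$-porous for small $h$, uniformly in $\rho$.

Let $\xi_0,\xi'\in Y_\rho$ come from $\rho_0,\rho'\in\mathcal Z$, normalized to unit length. The point $\rho'$ is at distance $O_r(h)$, along its weak unstable leaf, from a point $U_{\rho_0}^-w$. Holonomy from the unit sphere in the fibre to the stable leaf is uniformly a $C^{1+\alpha}$ local diffeomorphism. Hence
$$w=hQ(\xi'-\xi_0)+o(h),$$
where $Q$ is linear, is independent of $\xi'$, and satisfies $\|Q^{\pm1}\|\le C$.

Put $B_t=hD_t^-(\rho_0)Q$ for those $t$ with $\frac32r\le\ell(\rho_0,t)\le(\Lambda-1)r$. Since $\|B_t\|$ is comparable to $e^{-\ell(\rho_0,t)}$, this path has the required endpoints.

Given $\omega\neq0$, apply (H) to the stable leaf of $\varphi_{-t}\rho_0$ in the direction $B_t\omega$. It gives a centre $\tau B_t\omega$ with $|\tau B_t\omega|\le R_0$. Suppose that $|B_t(\xi'-\xi_0-\tau\omega)|<\varepsilon_0$. Since $D_t^-w=B_t(\xi'-\xi_0)+o(1)$, we get
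$$A(\varphi_{-t}\rho')\ge2\varepsilon_0-o(1).$$
By (L2) and (L3), $|\ell(\rho',t)-\ell(\rho_0,t)|\le C$. So $[t-R_0,t+R_0]$ lies in the range of integration in (5.2) for $\rho'$. This contradicts $\rho'\in\mathcal Z$. Thus (3.1) holds and the claim is proved.

*Step 3: conclusion.* Apply Proposition 3.2 in adjoint form, treating the variable along $\mathbb R\eta$ as a parameter. It gives
$$c_1\int|\zeta\hat f_\rho|^2d\xi\le\int_{|\xi|>R}|\zeta\hat f_\rho|^2d\xi+\int_{(x,\eta+h\xi)\notin\mathcal Z}|\zeta\hat f_\rho|^2d\xi .$$
Integrate over $\rho\in\Omega$. By (5.4) and dominated convergence in $\xi$, we obtain $c_1\le c_1/2+\|F\|^2_{L^2(\Omega\setminus\mathcal Z)}+o(1)$. ∎

## 6. Proof of Theorem B

Let $p_1$ be the product of $a_1$ with a radial cutoff in $C_c^\infty(T^*M\setminus0)$ that equals $1$ near $\overline\Omega$.

**Proposition 6.1.** *There is no sequence $h\to0$, $u\in L^2(M)$, $\mu\in\mathbb C$, with $\|u\|=1$ and $\|(P-1)u\|=O(h)$, satisfying either of the following.*

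* **(D)** *$a\in C^\infty(M)$, $V=e^{-i\sqrt{-\Delta}-a}$, $|\mu|\to1$, and $\|(V-\mu)u\|=O(h^\varepsilon)$ for a fixed $\varepsilon>0$.*
* **(O)** *$V=e^{-i\sqrt{-\Delta}}$, $|\mu|=1$, $\|(V-\mu)u\|=o(1/\log(1/h))$, and $\|\operatorname{Op}_h(p_1)u\|\to0$.*

*Proof.* Suppose such a sequence exists. Fix a large $r$, and set
$$\kappa=\max\Big\{\big|\log|\mu|\big|^{1/2},\frac1{\log(1/h)}\Big\},\qquad W=e^{\kappa G},\qquad F=Tu,\qquad\Phi=\frac{WF}{\|WF\|}.$$
Then $\kappa\to0$, $|\mu|=1+o(\kappa)$, and $1\le W\le h^{-o(1)}$. In case (O), $W$ is bounded. In both cases, an error of size $O_r(h^\nu)+O(\|(V-\mu)u\|)$ remains $o(\kappa)$ after multiplication by $W$. By Lemma 4.2, $T^*F=u+O_r(h^\nu)$ and $\|WF\|\ge\|F\|\to1$.

*Step 1: an upper bound.* Define $\mathcal V$ on $L^2(\Omega)$ by $\mathcal Vf=(TVT^*f)\circ\varphi_1$. Then $\|\mathcal V\|\le1+O_r(h^\nu)$, and $\mathcal VF=\mu F\circ\varphi_1$ up to an error of the above kind. Multiply by $W$ and use Lemma 4.3, (5.3) and (5.1):
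$$\big\|\mathcal V\Phi-\mu\,(e^{\kappa(q-a_1)}\Phi)\circ\varphi_1\big\|\le C\kappa\delta+o(\kappa). \tag{6.1}$$
Since $\varphi_1$ preserves volume, $\|e^{\kappa(q-a_1)}\Phi\|\le1+C\kappa\delta+o(\kappa)$. Jensen's inequality gives
$$\int(q-a_1)|\Phi|^2\le C\delta+o(1). \tag{6.2}$$

*Step 2: the weighted state lives on $K$.* Let $v=T^*\Phi$. Applying (5.3) to $TT^*$ gives $Tv=\Phi+o(1)$. Hence $\|v\|$, $\|Tv\|$ and $\|\psi(P)v\|$ all tend to $1$. Along a subsequence, $v$ has a semiclassical measure $m$ of mass one, carried by $\{\psi=1\}$.

By (6.1), $TVv=\mu Tv+o(1)$. Applying $T^*$ gives $\psi(P)^2Vv=\mu v+o(1)$. Since $V$ is a contraction and $0\le\psi\le1$, it follows that $Vv=\mu v+o(1)$. We claim that $m$ is $\varphi_1$-invariant and that $\int a_1\,dm=0$.

In case (D), write $V^t=e^{t(-i\sqrt{-\Delta}-a)}$. Then
$$2\int_0^1\|a^{1/2}V^tv\|^2dt=\|v\|^2-\|Vv\|^2\to0 .$$
By Duhamel's formula, $V^tv=e^{-it\sqrt{-\Delta}}v+o(1)$ uniformly for $t\in[0,1]$. Egorov's theorem now gives both claims.

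In case (O), invariance follows from Egorov's theorem. By (4.1) and (5.3),
$$T\operatorname{Op}_h(p_1)v=\frac{WT\operatorname{Op}_h(p_1)u}{\|WF\|}+o(1)\to0,$$
so $\int a_1^2\,dm=0$.

In both cases, $m$ is therefore supported in the cone over $K$.

*Step 3: the contradiction.* We have $\operatorname{Op}_h(p_1)v\to0$, so Lemma 4.3 gives $\|a_1\Phi\|\le C\delta+o(1)$. Combining (6.2) with Proposition 5.2, we obtain
$$c_2/r\le Ce^{-r/2}.$$
The constants are independent of $r$, so this is false for large $r$. ∎

**Proof of (1.3).** Take $a=|p|^2$ on $S^*M$. If (1.3) fails, there is a sequence with $\|u\|=1$, $\operatorname{Op}_h(p)u\to0$ and $(P^2-1)u=o(h/\log(1/h))$. Its semiclassical measures are flow-invariant and vanish on $\{p\ne0\}$, so they are carried by $K$. Thus (O) holds with $\mu=e^{-i/h}$, which is impossible.

**Proof of (1.2).** The operator is Fredholm of index zero, and by conjugation we may assume $\operatorname{Re}\tau>0$. If (1.2) fails for every $\gamma$, there is a sequence with $h=1/\operatorname{Re}\tau\to0$, $\operatorname{Im}\tau\to0$, $\|u\|=1$ and
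$$(P^2-1)u=2ihu'+O(h^{1+\varepsilon}),\qquad u'=(a+\operatorname{Im}\tau)u .$$
Commuting $P^2$ with $a$ gives $(P^2-1)u'=O(h)$. Hence $(P+1)^{-1}u'=\frac12u'+O(h)$. Applying $(P+1)^{-1}$ to the equation, we get $(\sqrt{-\Delta}-ia-\tau)u=O(h^\varepsilon)$. So (D) holds with $\mu=e^{-i\tau}$, which is impossible.

**Proof of (1.1).** The damped wave equation generates a contraction semigroup on the energy space $(H^1/\mathbb C)\times L^2$, and its generator has compact resolvent. Since $a\not\equiv0$, there is no imaginary eigenvalue: nonzero ones are excluded by unique continuation, and zero by $\int a>0$.

By (1.2), the resolvent of the generator is then holomorphic and polynomially bounded in a half-plane $\operatorname{Re}\lambda\ge-\gamma'$, with $\gamma'>0$. Shifting the contour in the inverse Laplace transform gives (1.1) for large $s$. Interpolation with the contraction bound gives it for every $s>0$. This completes the proof of Theorem B. ∎

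## 7. Proof of Theorem C

The idea is that a horocycle arc is determined, to very high accuracy, by the two endpoints of a tiny segment in its past. There are therefore few candidates for an arc that avoids a given open set. A random perturbation makes each candidate very unlikely to succeed.

### 7.1. Reduction

Identify all unit sphere bundles with the bundle $\Sigma$ of directions, embedded in a Euclidean space. Let $O\subset\Sigma$ be nonempty and open, and let $C_*\in\mathbb N$. Define $\mathcal B(O,C_*)$ as the set of $g\in\mathcal G$ admitting a curve $\sigma:[0,1]\to\Sigma$ such that $\sigma_t=\varphi_t\circ\sigma$ satisfies:

* **(a)** $|\sigma_{-t}(s)-\sigma_{-t}(s')|\le C_*e^{-t}|s-s'|$ for $t\ge0$;
* **(b)** $|\sigma_{-t}(s)-(1-s)\sigma_{-t}(0)-s\sigma_{-t}(1)|\le C_*e^{-2t}$ for $t\ge0$;
* **(c)** $\operatorname{dist}(\pi\sigma_t(s),\pi\sigma_{t'}(s'))\ge C_*^{-1}(|s-s'|+|t-t'|)$ for $t,t'\in[0,1/C_*]$;
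* **(d)** $\sigma_t(s)\notin O$ for $t\ge0$.

This set is closed in $\mathcal G$, by the Arzelà–Ascoli theorem. By (2.2) and Taylor's formula, every short arc $\sigma(s)=U^+_\rho(sy)$, $y\neq0$, satisfies (a)–(c) for some $C_*$.

We show that each $\mathcal B(O,C_*)$ has empty interior. Baire's theorem, with $O$ ranging over a countable base, then proves Theorem C for unstable horocycles. Time reversal gives the stable ones.

### 7.2. Random metrics

Fix $g\in\mathcal G$ and $k\ge3$, and let $\epsilon\to0$. Take an $\epsilon^2$-dense set $\mathcal P\subset M$ with $O(\epsilon^{-2d})$ points. Fix an even function $0\le\chi\in C_c^\infty((-1,1))$ of integral one.

For $p\in\mathcal P$, choose $\omega_p$ independently and uniformly in the unit ball of $T_pM$. With $X_p=\epsilon^{-1}\exp_p^{-1}$, define
$$g_\omega=e^{2f_\omega}g,\qquad f_\omega=\tau\sum_{p\in\mathcal P}\langle\omega_p,X_p\rangle\chi(|X_p|),\qquad\tau=\epsilon^{k+2d+3}.$$
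Then $\|f_\omega\|_{C^k}=O(\epsilon^3)$. All these metrics have curvature in $[-b^2,-1]$ for a fixed $b<2$, so their time-$t$ flows are $Ce^{b|t|}$-Lipschitz. Since $k$ is arbitrary, it suffices to prove
$$\mathbb P\big(g_\omega\in\mathcal B(O,C_*)\big)\to0. \tag{7.1}$$

Choose nonempty open sets $O''\Subset O'\Subset O$. For $x,z\in\widetilde M$, let $\Theta_\omega(x,z)$ be the initial direction of the $g_\omega$-geodesic from $x$ to $z$. We need three facts about geodesics of length $L$, where $5\le L=O(\log(1/\epsilon))$.

**(F1) First variation.** Under a conformal variation $\dot f$, the normal variation field $Z$ of the geodesic from $x$ to $z$ solves
$$Z''+\mathcal RZ=\nabla^\perp\dot f,\qquad Z(0)=Z(L)=0,$$
where $\mathcal R\le-1$ is the curvature operator. The maximum principle gives $|Z|+|Z'|\le C\|\nabla\dot f\|_\infty$. Hence all $g_\omega$-geodesics from $x$ to $z$ are $O(\epsilon^2)$-close as parametrized curves in $\Sigma$.

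Let $S$ be the Jacobi tensor with $S(0)=I$ and $S(L)=0$. Green's formula gives
$$\dot\Theta=-\int_0^LS(t)^T\nabla^\perp\dot f\,dt. \tag{7.2}$$
By comparison, $\|S(t)\|\le e^{-t}$, and $\|S(t)^{-1}\|\le C$ for $t\le1$.

**(F2) Jacobians.** For $z$ on the $g$-sphere of radius $L$ about $x$,
$$|\det\partial_z\Theta_\omega|\le Ce^{o(1)L}|\det\partial_z\Theta_0| .$$
Indeed, each Jacobian is comparable to $\exp(-\int_1^L\operatorname{tr}\mathcal U\,dt)$, where $\mathcal U\ge I$ is the shape operator of the spheres about $x$. It solves $\mathcal U'+\mathcal U^2+\mathcal R=0$. By (F1), the curvature operators in parallel frames differ by $o(1)$. The Riccati equation is contracting on $\mathcal U\ge I$, so the solutions also differ by $o(1)$.

**(F3) Escape.** There is $c_0>0$ such that, for each $x$, the directions at $x$ whose $g$-geodesic avoids $O''$ during $[0,L]$ have measure $O(e^{-c_0L})$. For Liouville measure, this follows from the volume lemma and the negativity of the unstable pressure of a proper closed invariant set [BR]. The version for a fibre follows by thickening along small weak stable discs.

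### 7.3. A finite family of events

Choose $N=C_1\log(1/\epsilon)$ and then $N'=C_2N$, with $C_1,C_2$ large enough that
$$\tau^{-n}e^{-c_0N/2}\le\epsilon^{2d+3},\qquad e^{-2N'}e^{b(N'+N+1)}\le\epsilon^3. \tag{7.3}$$
The second inequality can be arranged because $b<2$.

Let $\mathcal L$ be the family of Euclidean segments $l:[0,1]\to\mathbb R^{\dim}$ in the ambient space whose endpoints lie in a fixed $e^{-2N'}$-net of $\Sigma$. We may assume $|\mathcal L|\le\epsilon^{-C_3}$. Fix an integer $m>C_3$, and then a large constant $t_*=t_*(m)$. Put $I=[\frac1{3C_*},\frac2{3C_*}]$.

Take $l\in\mathcal L$, numbers $s_1,\dots,s_m\in\epsilon^2\mathbb Z\cap[0,1]$, and points $p_1,\dots,p_m\in\mathcal P$. Let $\gamma_i$ be the $g_\omega$-orbit for which $\gamma_i(-N')$ is a fixed point of $\Sigma$ nearest to $l(s_i)$. Let $\mathsf E(l,s,p)$ be the event that there are times $t_i\in I$ with the following properties.

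1. Each $\gamma_i$ avoids $O'$ during $[0,N+1]$.
2. $\operatorname{dist}(\pi\gamma_i(t_i),p_i)\le C\epsilon^2$.
3. For $-N'\le t\le t_*$, we have $\pi\gamma_j(t)\in B(p_i,2\epsilon)$ only if $j=i$ and $|t-t_i|\le3\epsilon$.

There are $O(\epsilon^{-C_3-(2d+2)m})$ such events. The next two lemmas therefore bound the probability in (7.1) by $O(\epsilon^{m-C_3})$, which tends to zero.

**Lemma 7.1.** *For small $\epsilon$, if $g_\omega\in\mathcal B(O,C_*)$, then some event $\mathsf E(l,s,p)$ occurs.*

*Proof.* Let $\sigma$ satisfy (a)–(d). We use the following consequence of (c):

$(*)$ For any orbit segment of length one, the set of $s$ for which $\{\sigma_t(s):t\in I\}$ comes within distance $\epsilon'$ of the segment has measure $O(\epsilon')$.

To see this, cut the segment into pieces of length $1/(10C_*)$. By (c), two parameters $s$ associated with the same piece differ by $O(\epsilon')$.

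Fix $\iota>0$ much smaller than the injectivity radius. Call $s$ *recurrent* if $\sigma_t(s)$ is within $\sqrt\epsilon$ of $\pm\sigma_{t'}(s)$ for some $t\in I$ and $t'\in[-N',t_*]$ with $|t-t'|\ge\iota$.

For $t'\in[-j-1,-j]$, condition (a) puts $\sigma_{t'}(s)$ within $Ce^{-j}$ of $\sigma_{t'}(0)$. By $(*)$, the times $t'\le-j_0$ account for a set of recurrent $s$ of measure $O(e^{-j_0}+N'\sqrt\epsilon)$. Fix $j_0$ so that this is less than $1/4$.

Now suppose $t'\in[-j_0,t_*]$. An orbit never contains both a vector and its opposite. By compactness, $\sigma_t(s)$ must then be $o(1)$-close to one of the finitely many closed $g$-geodesics of length at most $j_0+t_*+1$. By $(*)$, these $s$ have measure $o(1)$. So the non-recurrent $s$ have measure at least $1/2$.

Call $(s,t)\in[0,1]\times I$ *good* if
$$\operatorname{dist}(\pi\sigma_t(s),\pi\sigma_{t'}(s))>3\epsilon\quad\text{for all }t'\in[-N',t_*]\text{ with }|t-t'|\ge\iota .$$
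For non-recurrent $s$, every approach within $3\epsilon$ occurs at an angle at least $c\sqrt\epsilon$. Each unit length of the orbit therefore excludes a set of $t$ of measure $O(\sqrt\epsilon)$. Since $N'\sqrt\epsilon\to0$, the good pairs have measure at least $|I|/4$.

Choose $m$ good pairs $(s_i,t_i)$ independently and uniformly. The $3\epsilon$-neighbourhood of a geodesic of length $O(N')$ is covered by $O(N'/\epsilon)$ balls of radius $4\epsilon$. By (c), for $i\ne j$, the probability that $\pi\sigma_{t_i}(s_i)$ lies within $3\epsilon$ of $\{\pi\sigma_t(s_j):-N'\le t\le t_*\}$ is $O(N'\epsilon)$. So there is a choice for which this never happens.

Choose $p_i\in\mathcal P$ within $\epsilon^2$ of $\pi\sigma_{t_i}(s_i)$, and round $s_i$ to the grid. By (a), rounding moves the orbits by $O(\epsilon^2)$ on $[-N',t_*]$. By (b), some $l\in\mathcal L$ is $O(e^{-2N'})$-close to $\sigma_{-N'}$. By (7.3), $\gamma_i(t)$ is then $O(\epsilon^3)$-close to $\sigma_t(s_i)$ on $[-N',N+1]$. Properties 1–3 follow. ∎

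**Lemma 7.2.** *If $t_*$ is large enough, then $\mathbb P(\mathsf E(l,s,p))\le C_m\epsilon^{(2d+3)m}$ for small $\epsilon$.*

*Proof.* Condition on all $\omega_p$ with $p\notin\{p_1,\dots,p_m\}$. Suppose the event occurs for one value $\omega^0$ of the remaining variables. By property 3, the orbits miss the remaining bumps during $[-N',0]$. So $\gamma_i(0)=(x_i,\vartheta_i)$ is the same for all values of these variables.

Let $e_i\in T_{p_i}M$ be the direction of $\gamma_i(t_i)$ for $\omega^0$, read in normal coordinates. Condition also on the numbers $\langle\omega_{p_i},e_i\rangle$. The remaining variable, still called $\omega$, ranges over a convex set $\mathcal C\subset\prod_i e_i^\perp\cong\mathbb R^{nm}$. By Fubini's theorem it suffices to bound the Lebesgue measure of $\mathsf E\cap\mathcal C$.

Lift to $\widetilde M$. Let $z_i(\omega)$ be the point where $\gamma_i$ crosses the $g$-sphere of radius $N$ about $x_i$ at a positive time. The crossing is transversal by (F1), and
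$$\Theta_\omega(x_i,z_i(\omega))=\vartheta_i. \tag{7.4}$$

Fix $z=z(\omega)$, and consider the map $\Xi_z:\omega'\mapsto(\Theta_{\omega'}(x_i,z_i))_{i\le m}$ on $\mathcal C$. By (F1), all the geodesics involved are $O(\epsilon^2)$-close on $[0,t_*]$ to those for $\omega^0$. We compute $d\Xi_z$ using (7.2).

Before time $t_*$, geodesic $i$ meets only bump $i$ among the remaining bumps, and it does so once. During that passage $X_{p_i}=\epsilon^{-1}(t-t_i)e_i+O(\epsilon)$. So, for $\dot\omega_{p_i}\perp e_i$,
$$\int\nabla^\perp\dot f\,dt=\tau\big(\dot\omega_{p_i}+o(|\dot\omega_{p_i}|)\big).$$
A later passage at time $t$ contributes $O(\tau e^{-t})$. Successive passages through one bump are separated by a time bounded below. Therefore, in charts around the $\vartheta_i$,
$$d\Xi_z=\tau\big(\mathsf D+O(me^{-t_*})+o(1)\big).$$
Here $\mathsf D$ is block diagonal, with blocks $-S_i(t_i)^T$ evaluated at one fixed $\omega'$, and $\|\mathsf D^{-1}\|\le C$ independently of $m$ and $t_*$.

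Choose $t_*$ so large that the error is less than $1/(2\|\mathsf D^{-1}\|)$. Since $\mathcal C$ is convex, $\Xi_z$ is then injective, with Jacobian at least $(c\tau)^{nm}$. By (7.4), the map $\omega\mapsto z(\omega)$ is also injective. Differentiating (7.4) gives
$$(c\tau)^{nm}\le\Big|\det\frac{dz}{d\omega}\Big|\prod_i|\det\partial_z\Theta_\omega(x_i,z_i)| .$$

For $\omega\in\mathsf E$, property 1 and (F1) show that the $g$-geodesic from $x_i$ to $z_i(\omega)$ avoids $O''$. Integrate the last inequality over $\mathsf E\cap\mathcal C$, change variables to $z$, and use (F2) and (F3):
$$(c\tau)^{nm}\,|\mathsf E\cap\mathcal C|\le\big(Ce^{-c_0N+o(N)}\big)^m .$$
The lemma follows from (7.3). ∎

This proves (7.1), and with it Theorems C and A.
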